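\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,mathtools,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lock}{\operatorname{Lock}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Der}{\mathrm{D}}
\newcommand{\ret}{\mathsf{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
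\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tpsi}{\widetilde{\psi}}
\newcommand{\tx}{\widetilde{x}}

\begin{document}

\title{Joint typical periodic optimization: smooth potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hao, Huang, Jenkinson \& Li proved that the maximizing measure is periodic for an open dense set of pairs formed by an Axiom~A diffeomorphism without cycles and a H\"older or $C^1$ potential. We extend this to $C^s$ potentials for every $s\le\infty$, in every dimension, and we prove an almost sure version. For Axiom~A surface diffeomorphisms, for expanding maps in any dimension, and for hyperbolic rational maps, it is enough to perturb the potential. This proves the Yuan--Hunt conjecture for smooth potentials over these systems.
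\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $f$ be a continuous self-map of a compact metric space, and let $\phi$ be a continuous real function, the \emph{potential}. An $f$-invariant Borel probability measure is \emph{maximizing} if it attains
\[
Q(f,\phi)\coloneqq\max_\mu\int\phi\,\mathrm{d}\mu .
\]
We follow the terminology of \cite{HHJL25,HHJL26}. Given a space $\cP$ of potentials, write $\phi\in\Lock(f,\cP)$ if there is a periodic orbit $\cO$ whose invariant measure $\mu_\cO$ is the only maximizing measure of every potential near $\phi$ in $\cP$. Density of this open set is called \emph{typical periodic optimization} (TPO). For a space $\cF$ of maps, the \emph{joint locking set} $\Lock(\cF,\cP)$ consists of the pairs $(f,\phi)$ with $\phi\in\Lock(f,\cP)$. \emph{Joint TPO} means that the maximizing measure is unique and periodic on an open dense subset of $\cF\times\cP$.

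Hunt \& Ott \cite{HO96} (see also \cite{YHO00}) conjectured that optimal orbits are periodic for typical chaotic systems and typical smooth potentials, in the sense of measure. Yuan \& Hunt \cite{YH99} conjectured the same for generic smooth potentials over each expanding map and each Axiom~A diffeomorphism. For H\"older, Lipschitz and $C^1$ potentials, TPO is known from the work of Contreras \cite{Co16} and of Huang, Lian, Ma, Xu \& Zhang \cite{HLMXZ25}. In the same regularity, Hao, Huang, Jenkinson \& Li \cite{HHJL25,HHJL26} proved Joint TPO for several families, including Axiom~A diffeomorphisms without cycles and hyperbolic rational maps. On the measure-theoretic side, Hao, Koval \& Li \cite{HKL26}, building on \cite{BZ16,DLZ24}, proved that locking is prevalent among Lipschitz potentials on one-sided subshifts of finite type.

The proofs of TPO just mentioned subtract from $\phi$ a small multiple of the distance to a periodic orbit, or a smoothing of it. Such perturbations are not small in $C^2$. Beyond $C^1$, the only general result we know is that of Gao, Shen \& Zhang \cite{GSZ25}, on the circle. They proved TPO in every class $C^s$, and prevalence, for analytic expanding circle maps, and deduced TPO for generic smooth ones. They point out that the conjecture remained open for $s\ge2$ over an arbitrary expanding circle map.

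\subsection{Main results}\label{ss:main}

Let $M$ be a closed connected smooth manifold. Let $\cA^r(M)$ be the set of $C^r$ Axiom~A diffeomorphisms of $M$ with no cycles, with the $C^r$ topology. The case $s=1$ of the following theorem is contained in \cite[Theorem~A]{HHJL26}.

\begin{thmx}[\bf Joint TPO for smooth potentials]\label{A}
For all $r,s\in\N\cup\{\infty\}$, the joint locking set $\Lock(\cA^r(M),C^s(M,\R))$ is open and dense in $\cA^r(M)\times C^s(M,\R)$.
\end{thmx}

We deduce it from a statement about random perturbations. Embed $M$ in $(0,1)^d\subseteq\R^d$, and let $\ret$ be the nearest point retraction of a tubular neighbourhood onto $M$. For each \emph{level} $q\in\N$, fix a smooth partition of unity $\cB_q$ on $[0,1]^d$ with $O(e^{dq})$ members, each having support of diameter at most $e^{-q}$ and $C^s$ norm $O_s(e^{sq})$. Let $\cX_q$ consist of these functions and their products with the $d$ coordinate functions. Given $\ell>d+3$, put
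\begin{equation}\label{Xi}
\Xi\coloneqq\sum_{q\ge1}e^{-\ell q}\sum_{\xi\in\cX_q}\tau_\xi\,\xi ,
\end{equation}
where the \emph{parameters} $\tau_\xi$ are independent and uniform in $[-1,1]$. The law of $\Xi$ has compact support in $C^s$ whenever $s<\ell-d$.

We say that $f$ has the \emph{smooth TPO property} if, for every $\phi\in C^2(M,\R)$ and every $\ell>d+3$, almost surely $\phi+\Xi\in\Lock(f,C^1)$. In that case $\Lock(f,C^s)$ is prevalent in the sense of \cite{HSY92} for $2\le s<\infty$. It is also open and dense for $1\le s\le\infty$: the potential $\phi+\ve\Xi=\ve(\phi/\ve+\Xi)$ is almost surely locked, and so are its smooth approximations.

\begin{thmx}[\bf Smooth TPO for almost every diffeomorphism]\label{B}
Let $f\in\cA^\infty(M)$ and $\ell>d+3$, and let $\Xi_1,\dots,\Xi_d$ be independent copies of $\Xi$. If $\ve>0$ is small enough, then
\[
g\coloneqq\ret\circ\bigl(f+\ve(\Xi_1,\dots,\Xi_d)\bigr)
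\]
almost surely has the smooth TPO property.
\end{thmx}

For the following systems the map need not be perturbed.

\begin{thmx}[\bf Smooth TPO on surfaces]\label{C}
Every $C^2$ Axiom~A diffeomorphism of a closed surface has the smooth TPO property. The same holds in any dimension if every nonperiodic ergodic measure has only two distinct Lyapunov exponents.
\end{thmx}

\begin{thmx}[\bf Smooth TPO for expanding and rational maps]\label{D}
Every $C^1$ expanding map of a closed manifold has the smooth TPO property. So does every hyperbolic rational map of degree at least $2$.
\end{thmx}

This extends \cite[Theorems~B and~C]{HHJL26} to smooth potentials.

\begin{thmx}[\bf Joint TPO in complex dynamics]\label{E}
Let $\cF$ be the space of hyperbolic rational maps of a given degree at least $2$, or the family $z^2+c$, $c\in[-2,1/4]$. Then $\cF\times C^s(\widehat{\mathbb C},\R)$ has the Joint TPO property for every $s\in\N\cup\{\infty\}$.
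\end{thmx}

\begin{rem}
We do not prove that \emph{every} Axiom~A diffeomorphism in dimension at least $3$ has the smooth TPO property. The perturbation of the map in Theorem~\ref{B} is used only to secure Definition~\ref{nondeg}. Nor do we treat analytic potentials, or prevalence in $C^\infty$, both of which \cite{GSZ25} covers for analytic circle maps.
\end{rem}

\subsection{Overview of the proof strategy}

Suppose that $\psi=\phi+\Xi$ has no periodic maximizing measure. We reach a contradiction, almost surely, in four steps.

(1) By convexity, nearly maximizing measures have nearly the same statistics. It follows that some maximizing measure lives on a \emph{rigid} subshift $K$: all orbits that resemble $K$ on words of length $Dm$ have exactly the same frequencies of words of length $m$.

(2) A rigid subshift has linear complexity along a sequence of scales, and at those scales it contains \emph{polygons}. Roughly, a polygon is a long word $w$ with distinct pasts $L_i$ and distinct futures $R_i$, indexed cyclically, such that all the words $L_iwR_i$ and $L_iwR_{i+1}$ occur in $K$.

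(3) Both ways of matching pasts with futures are then optimal, so the corresponding Birkhoff sums of $\psi$ are tied to high precision.

(4) A coordinate function, cut off at a scale much coarser than that of $w$, distinguishes the two matchings by much more than this precision. It is smooth enough to be present in $\Xi$ with a useful amplitude. So a tie is unlikely, and zero entropy leaves too few polygons for one to occur.

For a diffeomorphism, step (4) may fail when two futures differ along a strong unstable direction. A random perturbation of the map removes this possibility.

\begin{rem}[\bf Relation to earlier work]
Random series like \eqref{Xi} are used in \cite{BZ16,DLZ24,HKL26}. Deriving zero entropy from \cite{BQ07} is due to Morris \cite{Mo08}. In the symbolic Lipschitz setting, \cite{HKL26} contains the almost sure form of that argument, the reduction to countably many subshifts of small entropy, and the principle that competing orbits have equal word frequencies. Step (1) is a smooth counterpart of these. Zero entropy is played against transversality in \cite{GSZ25}, where the argument of Lemma~\ref{reduction} also appears. Polygons are a quantitative form of cycles in the extension graphs of \cite{B+15}. Our use of Boshernitzan's condition \cite{Bos92} to control a cocycle follows an idea of Damanik \& Lenz \cite{DL06}. The main new ingredients are Proposition~\ref{polygon} and its use in Sections~\ref{s:axiomA} and~\ref{s:exp}.
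\end{rem}

\subsection{Organisation of the article}

Section~\ref{s:frame} sets up the hyperbolic framework. Section~\ref{s:rigid} is purely combinatorial, and Section~\ref{s:random} contains the almost sure properties of $\phi+\Xi$. Diffeomorphisms are treated in Section~\ref{s:axiomA}, and expanding and rational maps in Section~\ref{s:exp}. Three lemmas of a standard kind are proved in Appendix~\ref{app}.

\subsection{Notation}

Distances in $M$ are Euclidean distances in $\R^d$. The letters $c$ and $C$ denote positive constants that do not depend on the scale and may change from line to line. For quantities indexed by an infinite set of integers $n$, we write $A\preceq B$ if $A\le e^{o(n)}B$, and $A\approx B$ if $A\preceq B\preceq A$.

Subshifts are two-sided, $\sigma$ is the shift, and $x_I$ is the word read by a sequence $x$ on the integers of an interval $I$. For a subshift $K$, let $N(n)$ be its number of words of length $n$. The \emph{Rauzy graph} $\cG_n$ has these words as vertices, and each word of $K$ of length $n+1$ is an edge from its prefix to its suffix. The bi-infinite paths in $\cG_n$ form a subshift of finite type $K_n\supseteq K$, and $h_{\mathrm{top}}(K_n)\to h_{\mathrm{top}}(K)$. Let $p(n)$ be the length of a shortest directed cycle in $\cG_n$. Thus $p$ is nondecreasing, and two occurrences of a word of length $n$ in a point of $K_n$ are at least $p(n)$ apart. If $K$ is infinite and minimal, then $N(n)>n$ and $\cG_n$ is strongly connected.

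\section{Hyperbolic framework and codings}\label{s:frame}

We work in one of two settings:
\begin{enumerate}
\item[(\textbf{H})] $f$ is a $C^2$ Axiom~A diffeomorphism and $\Omega$ is its nonwandering set;
\item[(\textbf{E})] $f$ is a $C^1$ expanding map and $\Omega=M$, or $f$ is a hyperbolic rational map and $\Omega$ is its Julia set.
\end{enumerate}
In both, $f|_\Omega$ is expansive and has the shadowing property, and two orbit segments that stay close are exponentially close away from their ends (see \cite{KH95}). Except in statements about locking, invariant measures and $Q(\psi)=Q(f,\psi)$ refer to $f|_\Omega$. The \emph{deficit} of an invariant measure $\nu$ is $Q(\psi)-\int\psi\,\mathrm{d}\nu$. We use two known results, valid for every Lipschitz $\psi$.

\smallskip
(\textbf{ML}) (Ma\~n\'e lemma \cite{Bou11,STY24}.) There is a Lipschitz $u\colon\Omega\to\R$ such that $\tpsi\coloneqq\psi-Q(\psi)+u-u\circ f\le0$ on $\Omega$. Hence $\tpsi$ vanishes on the support of any maximizing measure, and every invariant measure carried by that support is maximizing.

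\smallskip
(\textbf{BQ}) (Bressaud \& Quas \cite{BQ07}.) For each $A>0$ and all large $P$, some periodic orbit of period at most $P$ has deficit at most $P^{-A}$. (The result for subshifts of finite type passes to $\Omega$ through a Markov partition.)

\begin{definition}
A \emph{coding} is a subshift of finite type $\Sigma$ with a continuous map $\pi\colon\Sigma\to\Omega$ such that $\pi\sigma=f\pi$. In case (H) we require $\pi$ to be injective. In case (E) we require that $\pi x=\pi y$ if and only if $x_{[0,\infty)}=y_{[0,\infty)}$. A \emph{cylinder of order $k$} prescribes the coordinates in a subinterval of $[-k,k]$ in case (H), and of $[0,k]$ in case (E).
\end{definition}

Fix $\kappa\in\N$ such that $e^\kappa$ exceeds the Lipschitz constant of $f$, and in case (H) also that of $f^{-1}$.

\begin{lemma}\label{coding}
\begin{enumerate}[label=\rm(\roman*)]
\item There are only countably many codings.
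\item There is $\chi_0>0$ such that, for each coding, $|\pi x-\pi y|\le Ce^{-\chi_0k}$ whenever $x,y$ agree on $[-k,k]$.
\item For each coding, all large $k$, and each cylinder $Z$ of order $k$, we have $\one_Z=\theta_Z\circ\pi$, where $\theta_Z$ is a sum of distinct members of $\cB_{\kappa k}$.
\item Each minimal subset of $\Omega$ with zero entropy equals $\pi(K)$ for some coding $(\Sigma,\pi)$ and some minimal subshift $K\subseteq\Sigma$ with zero entropy.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lock}
Let $\cO$ be a periodic orbit of $f$, let $q$ be large, and let $\zeta_\cO$ be the sum of the members of $\cB_q$ that vanish on $\cO$. If $\psi\in C^1(M,\R)$ and $\mu_\cO$ is maximizing for $\psi$ on $M$, then $\psi-\ve\zeta_\cO\in\Lock(f,C^1)$ for all $\ve>0$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}.

\section{Rigid subshifts and polygons}\label{s:rigid}

\begin{definition}[\bf Rigid subshifts]
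An infinite minimal subshift $K$ is \emph{rigid} if there is an integer $D\ge2$ such that, for all large $m$, all invariant probability measures on $K_{Dm}$ agree on the cylinders of length $m+1$.
\end{definition}

\begin{lemma}\label{linear}
A rigid subshift $K$ has a unique invariant probability measure $\mu$, and
\begin{equation}\label{girth}
p(n)>n/D\qquad\text{for all large }n.
\end{equation}
There is an infinite set of integers $n$, called \emph{good}, for which $N(n)\le Cn$ and $\mu[w]\ge c/n$ for every word $w$ of $K$ of length at most $n$. In particular $K$ has zero entropy.
\end{lemma}

\begin{proof}
Unique ergodicity is immediate, and $\mu$ has full support. Let $m$ be large. A shortest cycle in $\cG_{Dm}$ contains each word $w$ of length $m$ with frequency $\mu[w]>0$. Hence
\begin{equation}\label{basic}
m<N(m)\le p(Dm)\le N(Dm)\qquad\text{and}\qquad\mu[w]\ge1/N(Dm).
\end{equation}
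This gives \eqref{girth}, and reduces the lemma to showing that $\liminf N(n)/n<\infty$.

We claim that two paths in $\cG_{Dm}$ with the same endpoints and with lengths $l,l'<p(m)$ coincide. For a word $w$ of $K$ of length $m+1$, let $b_w$ and $b_w'$ count the edges of the two paths that begin with $w$. Close both paths by the same return path. Both closed paths contain $w$ with frequency $\mu[w]$, so
\[
b_w-b'_w=(l-l')\mu[w].
\]
The left side is an integer and $0<\mu[w]\le1/p(m)$. Thus $l=l'$, and $b_w=b'_w$ for all $w$. Taking prefixes projects our paths to paths in $\cG_m$ with the same first vertex and the same edges. These repeat no vertex, since $l<p(m)$, so they are equal. The two words of length $Dm+l$ therefore share their first $m+l$ letters, as well as their last $Dm$ letters. This proves the claim.

Fix a vertex of $\cG_{Dm}$. The number of paths of length $l$ leaving it is nondecreasing in $l$, and by the claim its sum over $l<p(m)$ is at most $N(Dm)$. So at most $2N(Dm)/p(m)$ paths of length $\lfloor p(m)/2\rfloor$ leave it, and
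\[
N\bigl(Dm+\lfloor p(m)/2\rfloor\bigr)\le2N(Dm)^2/p(m).
\]
Replacing $m$ by $Dm$ and using \eqref{basic}, we obtain
\begin{equation}\label{growth}
N\bigl(\lceil N(m)/2\rceil\bigr)\le2N(D^2m)^2/N(m).
\end{equation}

Suppose that $N(D^2m)>D^8N(m)$ for all large $m$. Then $N(m)\ge cm^4$, and \eqref{growth} with $m=\lfloor n/D^2\rfloor$ gives $N(n^3)\le N(n)^2$ for large $n$. Iteration gives $n^{3^i}<N(n)^{2^i}$ for all $i$, which is absurd. So $N(D^2m)\le D^8N(m)$ for infinitely many $m$. For these, \eqref{growth} gives $N(n)\le4D^{16}n$ at $n=\lceil N(m)/2\rceil$.
\end{proof}

A bounded pseudometric $\varrho$ on a subshift of finite type $\Sigma$ is \emph{expanding} if it is bounded away from zero on the pairs with $x_0\ne y_0$, and there are $\alpha,\alpha'>0$ such that
\begin{equation}\label{expanding}
ce^{\alpha t}\varrho(x,y)\le\varrho(\sigma^tx,\sigma^ty)\le Ce^{\alpha't}\varrho(x,y)
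\qquad\text{whenever }x_{[0,t)}=y_{[0,t)}.
\end{equation}
If $t$ is the first nonnegative position at which $x$ and $y$ differ, then $ce^{-\alpha't}\le\varrho(x,y)\le Ce^{-\alpha t}$. The \emph{standard} example is $\varrho(x,y)=e^{-t}$, with $\alpha=\alpha'=1$.

\begin{prop}[\bf Polygons]\label{polygon}
Let $K\subseteq\Sigma$ be rigid and let $\varrho$ be an expanding pseudometric on $\Sigma$. There are $J\ge2$ and $c_0\in(0,1)$ with the following property. For infinitely many good $n$ there exist a number $\gamma$ with $e^{-\alpha n/2}\preceq\gamma\le e^{-c_0n}$, an integer $0\le j=o(n)$, and points $x^i,\tx^i\in K_{\lfloor c_0n\rfloor}$, $i\in\Z/J\Z$, such that:
\begin{enumerate}[label=\rm(\roman*)]
\item the orbits of these $2J$ points stay within $\varrho$-distance $e^{-c_0n}\gamma$ of $K$;
\item these points all agree on $[0,c_0n]$, and $\varrho(x^i,x^{i+1})\approx\gamma$;
\item $\tx^i$ agrees with $x^i$ on $[-c_0n,0]$, and $\varrho(\tx^i,x^{i+1})\le e^{-c_0n}\gamma$;
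\item if $0<\beta<c_0$, $k=\lfloor\beta n\rfloor$ and $n$ is large, then the conditions $x^i_{[t,t+k]}=x^1_{[-j,k-j]}$ and $|t+j|\le k/(4D)$ force $i=1$ and $t=-j$.
\end{enumerate}
\end{prop}

\begin{proof}
Throughout, $n$ is good and large.

\smallskip
\emph{Step 1. Two periodic orbits near $K$.}
Let $P(b)$ be the least period of a periodic orbit contained in the $e^{-b}$-neighbourhood of $K$. For $b\in[\alpha n/4,\alpha n/2]$, this neighbourhood contains $K_n$, and every orbit contained in it lies in $K_{\lfloor cn\rfloor}$. So $cn\le P(b)\le Cn$ by Lemma~\ref{linear}. Cutting the range of $b$ into a large fixed number of equal parts, we find $b'<b''$ in it with
\[
b''-b'\ge cn\qquad\text{and}\qquad P(b'')<2P(b').
\]
Let $\cO$ be an orbit attaining $P(b'')$.

Distinct points of $\cO$ are at distance at least $ce^{-b'}$. Indeed, write them as $x$ and $\sigma^tx$ with $0<t\le P(b'')/2<P(b')$, and suppose that $\varrho(x,\sigma^tx)\le e^{-b'}$. Then $t\ge cn$ by \eqref{girth}, and the periodic sequence $z$ repeating $x_{[0,t)}$ belongs to $\Sigma$. By \eqref{expanding}, $\varrho(z,x)\le\frac12\varrho(z,\sigma^tx)$, whence $\varrho(z,\sigma^tx)\le2\varrho(x,\sigma^tx)$. By \eqref{expanding} again, the orbit of $z$ lies within $C\varrho(x,\sigma^tx)+e^{-b''}$ of $K$. Since $t<P(b')$, this number is at least $e^{-b'}$, as required.

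Consequently some point of $K$ is at distance at least $ce^{-b'}$ from $\cO$, for a smaller $c$. Otherwise the nearest point map $K\to\cO$ would commute with $\sigma$ and preserve the zeroth letter, and $K$ would be finite. Let $\cO'$ be the periodic orbit given by a simple cycle of $\cG_n$ through the word that this point reads on $[0,n]$. Then $\cO'$ also has a point at distance at least $ce^{-b'}$ from $\cO$. Put
\[
S\coloneqq\cO\cup\cO',\qquad\nu\coloneqq\mu_\cO-\mu_{\cO'} .
\]
The signed measure $\nu$ is invariant, $\nu(S)=0$, and $\card S\le Cn$.

\smallskip
\emph{Step 2. The largest scale at which they differ.}
For $A\subseteq S$ let $\iota(A)$ be the distance from $A$ to $S\smallsetminus A$, and put
\[
\gamma\coloneqq\max\{\iota(A):\nu(A)\ne0\}.
\]
The distances from the points of $S$ to $\cO$ leave a gap of length at least $ce^{-b'}/n$, and the points beyond this gap form a set of negative mass. So $\gamma\succeq e^{-b'}$, and every point of $S$ satisfies~(i). By rigidity, $\nu$ vanishes on the cylinders of length $\lfloor cn\rfloor$. If $\iota(A)$ exceeds their diameters, then $A$ is a union of their traces on $S$. Hence $\gamma\le e^{-cn}$.

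Choose $A$ of least cardinality with $\nu(A)\ne0$ and $\iota(A)=\gamma$. It cannot be split into two parts at distance at least $\gamma$, so its diameter is at most $Cn\gamma$. Fix $x^*\in A$.

\smallskip
\emph{Step 3. Rows and columns.}
Fix $\ve>0$ so small that points at distance $\preceq\gamma$ agree on $[0,3\ve n]$. Let $Y$ be the set of points of $S$ that agree with $x^*$ on $[\ve n,2\ve n]$. By \eqref{girth}, $\card Y$ is bounded. Pass to a subsequence on which it is constant, and label the points of $Y$.

For distinct $x,y\in Y$, let $t(x,y)$ be the last position before $\ve n$ at which they differ. We may assume that each ratio $t(x,y)/n$ converges, possibly to $-\infty$. Then there are an integer $j_0=o(n)$ and $c_1\in(0,\ve)$ such that each pair satisfies
\begin{equation}\label{gap}
|t(x,y)|<j_0\qquad\text{or}\qquad|t(x,y)|>c_1n.
\end{equation}
Put $\varrho'(x,y)\coloneqq\varrho(\sigma^{j_0}x,\sigma^{j_0}y)$. We may likewise assume that $\frac1n\log(\varrho'(x,y)/\gamma)$ converges for each pair.

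Let $W$ be the set of $y\in Y$ that agree with $x^*$ on $[j_0,2\ve n]$ and satisfy $\varrho'(y,x^*)\preceq\gamma$. It contains $A$. Two points of $W$ are in the same \emph{row} if they agree on $[-j_0,j_0]$; by \eqref{gap} they then agree on $[-c_1n,j_0]$. They are in the same \emph{column} if the above limit is negative. Both relations are equivalences, and points in different columns satisfy $\varrho'\approx\gamma$.

Every row $L$ has $\nu(L)=0$. To see this, suppose that $x\in L$, $y\in S$ and $\varrho(\sigma^{-j_0}x,\sigma^{-j_0}y)\le\gamma$. Then $x$ and $y$ agree on $[-j_0,2\ve n]$, and $\varrho'(x,y)\preceq\gamma$ by \eqref{expanding}, so $y\in L$. Thus $\iota(\sigma^{-j_0}L)>\gamma$, and $\nu(L)=\nu(\sigma^{-j_0}L)=0$.

Every column $R$ has $\nu(R)=0$. Let $t=\lfloor c_1n\rfloor$, and suppose that $x\in R$, $y\in S$ and $\varrho(\sigma^tx,\sigma^ty)\le\gamma$. Then $x$ and $y$ agree on $[t,2\ve n]$. So $y\in Y$, and by \eqref{gap} they agree on $[j_0,2\ve n]$. Now \eqref{expanding} gives $\varrho'(x,y)\le Ce^{-\alpha(t-j_0)}\gamma$, so $y\in R$. Thus $\iota(\sigma^tR)>\gamma$, and $\nu(R)=0$.

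\smallskip
\emph{Step 4. The polygon.}
Two points in one cell $L\cap R$ satisfy $\varrho\le C\varrho'<\gamma$. Hence $A$ is a union of cells, and some cell has nonzero mass. Join a row to a column when their cell has nonzero mass. This bipartite graph has an edge and, by Step~3, no vertex of degree one. So it has a cycle: there are distinct rows $L_i$ and distinct columns $R_i$, $i\in\Z/J\Z$, $J\ge2$, with $L_i\cap R_i$ and $L_i\cap R_{i+1}$ nonempty. We may assume that $J$ does not depend on $n$. Choose
\[
x^i\in\sigma^{j_0}(L_i\cap R_i),\qquad\tx^i\in\sigma^{j_0}(L_i\cap R_{i+1}),\qquad j\coloneqq2j_0 .
\]
Then (i)--(iii) hold for a small $c_0$. In (iv), if $t\ne-j$ then the word $x^1_{[k/3,2k/3]}$ occurs in $x^i$ at two places at most $k/(4D)$ apart, contrary to \eqref{girth}. If $t=-j$ then $L_i=L_1$, so $i=1$.
\end{proof}

\section{Random potentials}\label{s:random}

In this section $\phi$ is a fixed $C^2$ function, $\psi\coloneqq\phi+\Xi$, and $a\coloneqq\ell+3d+5$.

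\begin{lemma}\label{isolation}
Almost surely, for all large $q$, any two invariant measures $\nu,\nu'$ of deficit at most $e^{-aq}$ satisfy
\[
\sum_{\xi\in\cB_q}\Bigl|\int\xi\,\mathrm{d}\nu-\int\xi\,\mathrm{d}\nu'\Bigr|\le e^{-q}.
\]
\end{lemma}

\begin{proof}
Put $\delta\coloneqq e^{-(\ell+2d+3)q}$ and $E_\xi\coloneqq Q(\psi+\delta\xi)+Q(\psi-\delta\xi)-2Q(\psi)$. As a function of the coefficient of $\xi$, $Q$ is convex with slopes in $[0,1]$. So $E_\xi\ge0$, and its integral over all real values of this coefficient is at most $\delta^2$. The coefficient has density at most $e^{\ell q}$, so
\[
\mathbb P(E_\xi>e^{-aq})\le\delta^2e^{(\ell+a)q}=e^{-(d+1)q}.
\]
By the Borel--Cantelli lemma, almost surely $E_\xi\le e^{-aq}$ for all large $q$ and all $\xi\in\cB_q$. Testing $Q(\psi\pm\delta\xi)$ with $\nu$ and $\nu'$ gives $\delta\,|\int\xi\,\mathrm{d}(\nu-\nu')|\le E_\xi+2e^{-aq}$. Each of the $O(e^{dq})$ terms in the sum is therefore at most $3e^{-(d+2)q}$.
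\end{proof}

\begin{prop}\label{dichotomy}
Almost surely, either $\psi$ has a periodic maximizing measure, or there are a coding $(\Sigma,\pi)$ and a rigid $K\subseteq\Sigma$ such that $\pi(K)$ is the support of a maximizing measure.
\end{prop}

\begin{proof}
Assume the conclusion of Lemma~\ref{isolation}. We first show that every maximizing measure $\mu$ has zero entropy. By (BQ) there are periodic orbits $\cO_q$ of deficit at most $e^{-aq}$ with $\log\card\cO_q=o(q)$. Summing over the members of $\cB_q$ that vanish on $\cO_q$, we see that the points farther than $e^{-q}$ from $\cO_q$ have $\mu$-measure at most $e^{-q}$. Let $n=\lfloor q/\kappa\rfloor$. Divide these points into $e^{O(n)}$ sets, and the rest of $\Omega$ into at most $\card\cO_q$ sets, so that the first $n$ iterates of each set have diameter below the expansivity constant. This partition generates for $f^n$, so
\[
nh_\mu(f)\le\log2+\log\card\cO_q+O(ne^{-q})=o(n).
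\]

Now take a minimal subset of the support of a maximizing measure. By (ML) all its invariant measures are maximizing, so it has zero topological entropy. If it is finite, we are done. Otherwise write it as $\pi(K)$, as in Lemma~\ref{coding}~(iv), and choose $D\ge2$ with $\chi_0D/2>a\kappa$.

The function $\tpsi\circ\pi$ vanishes on $K$, so it is $O(e^{-\chi_0Dm/2})$ on $K_{Dm}$. For large $m$, invariant measures $\nu,\nu'$ on $K_{Dm}$ thus project to measures of deficit at most $e^{-a\kappa m}$. By Lemmas~\ref{coding}~(iii) and~\ref{isolation}, $|\nu(Z)-\nu'(Z)|\le e^{-\kappa m}$ for each cylinder $Z$ on $[0,m]$. If $\nu$ and $\nu'$ come from simple cycles of $\cG_{Dm}$, these masses are fractions with denominators at most $N(Dm)=e^{o(m)}$, so they are equal. The edge frequencies of any invariant measure on $K_{Dm}$ are a convex combination of those of simple cycles. Hence $K$ is rigid.
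\end{proof}

Given $n$, points $x^i,y^i\in\Sigma$ ($1\le i\le J$), and a scalar or vector function $\Phi$ on $\Sigma$, put
\begin{equation}\label{L}
\cL(\Phi)\coloneqq\sum_{|t|\le n}\ \sum_{i=1}^J\bigl(\Phi(\sigma^tx^i)-\Phi(\sigma^ty^i)\bigr).
\end{equation}
In particular we may take $\Phi=\one_Z\pi$, regarding $\pi$ as a map into $\R^d$.

\begin{lemma}[\bf Absence of ties]\label{ties}
Almost surely the following holds. Let $(\Sigma,\pi)$ be a coding, let $K\subseteq\Sigma$ have zero entropy, let $J,H\in\N$, and let $\beta\in(0,1)$ be rational. There is $n_0$ such that for all $n\ge n_0$, all $x^i,y^i\in K_{n_0}$, and all cylinders $Z$ of order $k=\lfloor\beta n\rfloor$,
\[
|\cL(\one_Z\pi)|\le e^{a\kappa k}\bigl(|\cL(\psi\circ\pi)|+e^{-Hn}\bigr).
\]
\end{lemma}

\begin{proof}
Fix $J,H,\beta$, and an integer $H'\ge2$ with $\chi_0(H'-1)>H$. Consider a coding whose entropy is so small that, for large $n$, there are at most $e^k$ ways to choose $2J$ words on $[-H'n,H'n]$. Every $K$ as in the statement has such a coding among its approximations $K_{n_0}$. By Lemma~\ref{coding}~(i), it suffices to prove the inequality almost surely for all points of one such coding.

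Fix a representative point for each word on $[-H'n,H'n]$. Replacing the $2J$ points by their representatives changes $\cL(\one_Z\pi)$ and $\cL(\psi\circ\pi)$ by $o(e^{-Hn})$. Let $q=\kappa k$ and $\xi\in\cX_q$. For given representatives, $\cL(\psi\circ\pi)$ is affine in $\tau_\xi$, with slope $e^{-\ell q}\cL(\xi\circ\pi)$. Therefore
\[
\mathbb P\bigl(|\cL(\xi\circ\pi)|>e^{(\ell+d+2)q}|\cL(\psi\circ\pi)|\bigr)\le e^{-(d+2)q}.
\]
The sum over $\xi$ and over the representatives is $O(e^{-q})$, so almost surely none of these events occurs for large $n$. By Lemma~\ref{coding}~(iii), each coordinate of $\one_Z\pi$ is a sum of $O(e^{dq})$ functions $\xi\circ\pi$ with $\xi\in\cX_q$. The result follows, since $a>\ell+2d+2$.
\end{proof}

\begin{lemma}\label{reduction}
If $\psi$ almost surely has a periodic maximizing measure, then almost surely $\psi\in\Lock(f,C^1)$.
\end{lemma}

\begin{proof}
An ergodic measure not carried by $\Omega$ can only be an attracting cycle of a rational map. So almost surely $\psi$ has a periodic maximizing measure on $M$. Fix one of the countably many periodic orbits $\cO$. By Lemma~\ref{lock}, each line in the direction $\zeta_\cO$ contains at most one potential that is maximized by $\mu_\cO$ but is not locked. Moving in this direction is a translation of finitely many parameters. By Fubini's theorem, $\psi$ is such a potential with probability zero.
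\end{proof}

\section{Axiom A diffeomorphisms: proof of Theorems~\ref{A}, \ref{B} and~\ref{C}}\label{s:axiomA}

We are now in case (H). Extend $f\circ\ret$ from a neighbourhood of $M$ to a compactly supported $C^2$ map $F\colon\R^d\to\R^d$. Given a coding and $x\in\Sigma$, put $z_t\coloneqq\pi\sigma^tx$ and $A_t\coloneqq\Der F(z_t)$. This matrix equals $\Der f$ on the tangent space and vanishes on the normal space. Let $\Pi^u_t$ and $\Pi^s_t$ be the projections associated with the splitting $\R^d=E^u\oplus(E^s\oplus(TM)^\perp)$ at $z_t$. Every bounded solution of $v_{t+1}=A_tv_t+e_t$ is given by
\begin{equation}\label{green}
v_t=\sum_{t'\in\Z}G_x(t,t')e_{t'},\qquad
G_x(t,t')\coloneqq
\begin{cases}
A_{t-1}\cdots A_{t'+1}\Pi^s_{t'+1}&\text{if }t'<t,\\
-\Der f^{\,t-t'-1}\,\Pi^u_{t'+1}&\text{if }t'\ge t.
\end{cases}
\end{equation}
We say that $\Sigma$ \emph{has rate} $\lambda<1$ if $\|G_x(t,t')\|\le C\lambda_1^{|t-t'|}$ on $\Sigma$ for some $\lambda_1<\lambda$.

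\begin{lemma}\label{estimates}
Let $\Sigma$ have rate $\lambda$, and let $x,y\in\Sigma$ agree on an interval $I$.
\begin{enumerate}[label=\rm(\roman*)]
\item For all $t$ we have $|\pi\sigma^tx-\pi\sigma^ty|\le C\lambda^{\dist(t,\Z\smallsetminus I)}$.
\item Let $I$ have length $m\ge1$, and let $x',y'\in\Sigma$ arise from $x,y$ by exchanging their parts to the right of $I$. If $\zeta\in C^2(M,\R)$ and $\Phi=\zeta\circ\pi$, then
\[
\sum_{t\in\Z}\bigl|\Phi(\sigma^tx)+\Phi(\sigma^ty)-\Phi(\sigma^tx')-\Phi(\sigma^ty')\bigr|\le C\|\zeta\|_{C^2}\,m\lambda^m .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix~\ref{app}.
\end{proof}

For a rigid $K\subseteq\Sigma$, let $\chi=\chi(K)>0$ be the least modulus of a Lyapunov exponent of its invariant measure. Over a uniquely ergodic system, the upper bound in the subadditive ergodic theorem is uniform for continuous cocycles \cite{Fu97}. So for each $\lambda\in(e^{-\chi},1)$ there is $T$ with $\|\Der f^T|E^s\|<\lambda^T$ and $\|\Der f^{-T}|E^u\|<\lambda^T$ on $\pi(K)$. By continuity,
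\begin{equation}\label{rate}
K_{n_0}\text{ has rate }\lambda\text{ for all large }n_0 .
\end{equation}
Put $\Gamma_x(n)\coloneqq\|\Der f^{-n}|E^u(\pi\sigma^nx)\|$. This cocycle is submultiplicative and is comparable to $\|G_x(0,n)\|$.

\begin{definition}[\bf Nondegenerate diffeomorphisms]\label{nondeg}
We call $f$ \emph{nondegenerate} if both $f$ and $f^{-1}$ have the following property. Let $K$ be a rigid subshift of a coding. For an infinite set of integers $n$, let $x\in K$ and $y\in K_{n'}$, where $n'\to\infty$, agree on $(-\infty,n)$ and differ at $n$. Then
\[
\Gamma_x(n)\succeq e^{-\chi n}\qquad\text{implies}\qquad|\pi x-\pi y|\succeq e^{-\chi n}.
\]
\end{definition}

\begin{theorem}\label{criterion}
A nondegenerate $C^2$ Axiom~A diffeomorphism has the smooth TPO property.
\end{theorem}

\begin{proof}
Let $\psi$ satisfy the conclusions of Proposition~\ref{dichotomy} and Lemma~\ref{ties}. By Lemma~\ref{reduction}, it suffices to exclude that $\pi(K)$ supports a maximizing measure for a rigid $K$. Suppose that it does. Rigidity and Lemma~\ref{ties} are unaffected by reversing time. Replacing $f$ by $f^{-1}$ if necessary, we may therefore assume that $\chi$ is the least positive exponent. Put $\lambda\coloneqq e^{-\chi}$. All sequences below lie in $K_{\lfloor cn\rfloor}$, so by \eqref{rate} we may use Lemma~\ref{estimates} with this $\lambda$, at the cost of factors $e^{o(n)}$.

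\smallskip
\emph{Step 1. A polygon inside $K$.}
Apply Proposition~\ref{polygon} with the standard pseudometric. Let $m$ be the largest integer such that all $2J$ points agree on $[0,m)$, and put $m_1\coloneqq\lfloor c_0n/5\rfloor$. By (ii) and (iii), $m=\log(1/\gamma)+o(n)$, so $c_0n\le m$ and $m+2m_1\le n$. The first nonnegative position at which $x^1$ and $x^2$ differ is $m+o(n)$. Moreover,
\begin{equation}\label{overlap}
\tx^i\text{ agrees with }x^i\text{ on }[-m_1,m),\quad\text{and with }x^{i+1}\text{ on }[0,m+m_1).
\end{equation}
By (i), the words read by the $2J$ points on $[-m_1,m+m_1)$ occur in $K$. Replace each point by a point of $K$ reading the same word. This preserves the properties just listed, and also (iv) for $\beta<c_0/10$.

We can choose $x^1$ so that
\begin{equation}\label{regular}
\Gamma_{\sigma^tx^1}(t'-t)\succeq\lambda^{t'-t}\qquad\text{uniformly for }0\le t\le t'\le n.
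\end{equation}
Indeed, the admissible choices form a cylinder $U\subseteq K$, and $\mu(U)\ge c/n$ since $n$ is good. By \eqref{girth} the sets $\sigma^{-l}U$, $0\le l\le c_0n/D$, are disjoint, so their union has measure bounded away from zero. Since $\frac1{2n}\log\Gamma_\cdot(2n)\to-\chi$ in measure, the union contains a point $\sigma^{-l}x^1$ at which $\Gamma(2n)\succeq\lambda^{2n}$. Split $[-l,2n-l]$ at $t$ and $t'$. Submultiplicativity, and the uniform upper bound on the two outer pieces, give \eqref{regular}.

Let $[x,y]$ denote the sequence with the negative coordinates of $x$ and the nonnegative coordinates of $y$. Put $y^i\coloneqq[x^i,x^{i+1}]$, and define $\cL$ by \eqref{L}. Note that $y^i$ agrees with $x^i$ on $(-\infty,m)$ and with $x^{i+1}$ on $[0,\infty)$.

\smallskip
\emph{Step 2. The tie.}
Put $\cS(x)\coloneqq\sum_{t\in\Z}\tpsi(\pi\sigma^tx)\le0$. It vanishes on $K$. If $x,y,x',y'$ are as in Lemma~\ref{estimates}~(ii), with a common interval of length $m+m_1$, then
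\[
|\cS(x')|\le|\cS(x)|+|\cS(y)|+e^{o(n)}\lambda^{m+m_1}.
\]
This follows by applying that lemma to $\psi$, since the coboundary in $\tpsi$ telescopes and $\cS(y')\le0$. By \eqref{overlap} we may apply it first to $x^i$ and $\tx^i$, and then to $[x^i,\tx^i]$ and $x^{i+1}$. We obtain $|\cS(y^i)|\preceq\lambda^{m+m_1}$.

Hence $|\cL(\tpsi\circ\pi)|\preceq\lambda^{m+m_1}$. The difference between $\cL(\tpsi\circ\pi)$ and $\cL(\psi\circ\pi)$ consists of values of $u$ at times $-n$ and $n+1$. Pair $y^i$ with $x^i$ at the first time and with $x^{i+1}$ at the second. By Lemma~\ref{estimates}~(i), this difference is $\preceq\lambda^n$. So
\begin{equation}\label{upper}
|\cL(\psi\circ\pi)|\preceq\lambda^{m+m_1}.
\end{equation}

\smallskip
\emph{Step 3. A function that breaks the tie.}
Fix a rational $\beta\in(0,c_0/10)$ with $a\kappa\beta<\chi c_0/5$. Put $k\coloneqq\lfloor\beta n\rfloor$, $t_0\coloneqq k-j$, and
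\[
Z\coloneqq\bigl\{x:x_{[-k,0]}=x^1_{[-j,k-j]}\bigr\}.
\]
Let $V_t$ be the term of $\cL(\one_Z\pi)$ with index $t$, and let $\Delta^i_t\coloneqq\pi\sigma^tx^i-\pi\sigma^ty^i$. For $t<m$ we have $V_t=\sum_i\one_Z(\sigma^tx^i)\Delta^i_t$. Since $t_0+k/(4D)\ge k$ for large $n$, the following cases cover all $t$.
\begin{itemize}
\item If $|t-t_0|\le k/(4D)$, then by (iv) $V_t=0$ unless $t=t_0$, and $V_{t_0}=\Delta^1_{t_0}$. Apply nondegeneracy to $\sigma^{t_0}x^1$ and $\sigma^{t_0}y^1$, using \eqref{regular}. This gives $|V_{t_0}|\succeq\lambda^{m-k}$.
\item If $t<t_0-k/(4D)$, then $|V_t|\preceq\lambda^{m-k+k/(4D)}$ by Lemma~\ref{estimates}~(i).
\item If $k\le t<m$, then $\one_Z(\sigma^tx^i)$ does not depend on $i$, so $V_t$ is $0$ or $\sum_i\Delta^i_t$. As formal sums of points,
\[
\sum_i(x^i-y^i)=\sum_i\bigl(x^i+[x^1,x^{i+1}]-[x^i,x^{i+1}]-[x^1,x^i]\bigr).
\]
Lemma~\ref{estimates}~(ii), applied to the coordinate functions, gives $|V_t|\preceq\lambda^m$.
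\item If $t\ge m$, then $\one_Z(\sigma^ty^i)=\one_Z(\sigma^tx^{i+1})$, and $|V_t|\preceq\lambda^m$ by Lemma~\ref{estimates}~(i).
\end{itemize}
So $V_{t_0}$ is exponentially larger than the sum of the other terms, and $|\cL(\one_Z\pi)|\succeq\lambda^m$. Lemma~\ref{ties}, with $H>\chi$, and \eqref{upper} now give $\lambda^m\preceq e^{a\kappa k}\lambda^{m+m_1}$. This contradicts the choice of $\beta$.
\end{proof}

\begin{prop}\label{generic}
The diffeomorphism $g$ in Theorem~\ref{B} is almost surely nondegenerate.
\end{prop}

\begin{proof}
Write $X=\ve(\Xi_1,\dots,\Xi_d)$. For small $\ve$, every $g$ belongs to $\cA^3(M)$, and its nonwandering set is the image of that of $f$ under a conjugacy close to the identity. By the implicit function theorem in $C^0(\Omega(f),\R^d)$, the conjugacy is a $C^2$ function of $X\in C^3$, with bounded derivatives. It carries the codings of $f$ to those of $g$. In this proof $F$, $\pi$, $A_t$, $G$ and $\Gamma$ refer to $g$, and $\kappa$ is chosen to serve for all $g$.

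\smallskip
\emph{Step 1. Exclusion of parameters.}
Fix a coding of $f$, rationals $\beta>0$ and $\lambda<e^{-6\beta}$, and a box $\cV$ in parameter space, given by finitely many rational intervals. Assume that $h_{\mathrm{top}}(\Sigma)<\beta/9$, and that $\Sigma$ has rate $\lambda$ uniformly on $\cV$. For $x,y\in\Sigma$ that agree on $(-n,n)$, put $E\coloneqq\lambda^{-n}(\pi x-\pi y)$. We claim that almost everywhere on $\cV$, for all large $n$, all such $x,y$, and all parameters $\tau$ of level at most $\beta n/d$,
\begin{equation}\label{exclusion}
|\partial_\tau E|\ge e^{-\beta n}\qquad\text{implies}\qquad|E|\ge e^{-5\beta n}.
\end{equation}

Let dots denote derivatives in $\tau$. The direction $\dot X$ is bounded in $C^3$, independently of the level. Differentiating $z_{t+1}=F(z_t)$ gives
\[
\dot z_{t+1}=A_t\dot z_t+\dot F(z_t),\qquad
\ddot z_{t+1}=A_t\ddot z_t+\Der^2F(z_t)(\dot z_t,\dot z_t)+2\Der\dot F(z_t)\dot z_t+\ddot F(z_t),
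\]
with coefficients Lipschitz in $z_t$. The difference $\Delta_t$ of two orbits therefore satisfies
\[
\dot\Delta_{t+1}=A_t\dot\Delta_t+O(|\Delta_t|),\qquad
\ddot\Delta_{t+1}=A_t\ddot\Delta_t+O(|\Delta_t|+|\dot\Delta_t|).
\]
By \eqref{green}, the bound of Lemma~\ref{estimates}~(i) also holds for $\dot\Delta_t$ and $\ddot\Delta_t$. This has two consequences. First, $|\partial_\tau^2E|\le C$. Second, replacing $x$ and $y$ by fixed representatives of their words on $[-2n,2n]$ changes $E$ and $\partial_\tau E$ by $O(\lambda^n)=o(e^{-5\beta n})$.

Fix two representatives and all parameters other than $\tau$. Cut the range of $\tau$ into $O(e^{\beta n})$ intervals, on each of which $\partial_\tau E$ varies by at most $\frac14e^{-\beta n}$. In each interval, the set where $|\partial_\tau E|\ge\frac12e^{-\beta n}$ and $|E|\le2e^{-5\beta n}$ has diameter $O(e^{-4\beta n})$. So this event has probability $O(e^{-3\beta n})$. There are $O(e^{\beta n})$ pairs of representatives and $O(e^{\beta n})$ choices of $\tau$. The Borel--Cantelli lemma proves the claim.

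There are countably many choices of the coding, $\beta$, $\lambda$ and $\cV$. Fix $g$ outside all the exceptional sets.

\smallskip
\emph{Step 2. A direction with large derivative.}
Let $K,x,y$ be as in Definition~\ref{nondeg}, with $\Gamma_x(n)\succeq e^{-\chi n}$. Fix a rational $\beta\in(0,\chi/12)$ and put
\[
\beta_1\coloneqq\frac{\beta}{2(d+\ell)\kappa},\quad k\coloneqq\lfloor\beta_1n\rfloor,\quad t_0\coloneqq n-k,\quad
Z\coloneqq\{\omega:\omega_{[0,k]}=x_{[t_0,n]}\}.
\]
Choose a rational $\lambda$ with $e^{-\chi}<\lambda<e^{-\chi(1-\beta_1)}$. Since $\beta_1<1/2$, we have $\lambda<e^{-6\beta}$. The inequalities behind \eqref{rate} persist under perturbation of $g$. So Step~1 applies to $\Sigma=K_{n_0}$, for some large $n_0$, and to some box containing our parameter.

Differentiate with respect to $X$ in the direction $\theta_Zv$, where $v\in\R^d$ is a unit vector and $\theta_Z$ comes from Lemma~\ref{coding}~(iii). Put $B\coloneqq\Der\ret\circ(f+X)$. It maps $\R^d$ onto the tangent space at the image point, with a bounded right inverse. Now $\dot z_{t+1}=A_t\dot z_t+\one_Z(\sigma^tx)B(z_t)v$, so $\dot z_t$ is bounded independently of $Z$, and the same holds for $y$. Subtract the two equations and use \eqref{green}, \eqref{rate} and Lemma~\ref{estimates}~(i). This gives
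\[
\Bigl|\dot\Delta_0-\sum_tb_t\,G_x(0,t)B(z_t)v\Bigr|\preceq e^{-\chi n},
\qquad b_t\coloneqq\one_Z(\sigma^tx)-\one_Z(\sigma^ty).
\]
Here $b_t=0$ for $t<t_0$, and $b_{t_0}=1$. Also $b_t=0$ for $t_0<t\le t_0+k/(3D)$. Indeed, a visit of $x$ or $y$ to $Z$ at such a time would repeat the word $x_{[t_0,t_0+k/2]}$ within $x$, contrary to \eqref{girth}. The later terms have total size $\preceq e^{-\chi(t_0+k/(3D))}$. For a suitable $v$, the term with $t=t_0$ has size at least $c\,\Gamma_x(t_0)$, and $\Gamma_x(t_0)\succeq e^{-\chi t_0}$ by submultiplicativity. Thus $|\dot\Delta_0|\succeq e^{-\chi t_0}$, and $|\dot E|\ge1$ for large $n$.

The direction $\theta_Zv$ is a combination of $O(e^{d\kappa k})$ parameter directions of level $\kappa k$, with coefficients $O(e^{\ell\kappa k})$. So one of these parameters has $|\partial_\tau E|\ge ce^{-(d+\ell)\kappa k}\ge e^{-\beta n}$. By \eqref{exclusion}, $|\pi x-\pi y|\ge e^{-(\chi+5\beta)n}$ for large $n$. Since $\beta$ is arbitrarily small, this is the required bound.

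For $g^{-1}$, the points agree on $(-n,\infty)$ and differ at $-n$, and the relevant cocycle is comparable to $\|G_x(0,-n)\|$. The same argument applies, with $t_0=k-n$, with $Z=\{\omega:\omega_{[-k,0]}=x_{[-n,t_0]}\}$, and with the order of the times reversed.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{B}]
Combine Proposition~\ref{generic} and Theorem~\ref{criterion}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{A}]
If $\phi$ is locked at $\cO$ in $C^s$, then $\mu_\cO$ maximizes $\phi+\ve\zeta_\cO$ for small $\ve>0$. So $\phi$ is locked in $C^1$ by Lemma~\ref{lock}, whose proof needs only $f\in C^1$. Hence $\Lock(\cA^r(M),C^s)$ is the intersection of $\cA^r(M)\times C^s$ with $\Lock(\cA^1(M),C^1)$. The latter set is open by \cite[Theorem~A]{HHJL26}, so the former is open too.

For density, it suffices to approximate a $C^\infty$ pair $(f,\phi)$ in $C^k\times C^k$, for any given finite $k\ge3$. Theorem~\ref{B}, with $\ell>d+k$, provides a map $g$ that is $C^k$-close to $f$ and a potential $\psi\in\Lock(g,C^1)$ that is $C^k$-close to $\phi$. By openness, we may replace $(g,\psi)$ by a nearby $C^\infty$ pair.
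\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{C}]
A nonperiodic ergodic measure has a positive and a negative exponent, so the second assertion contains the first. By Theorem~\ref{criterion} it suffices to check nondegeneracy, and the hypothesis is the same for $f$ and $f^{-1}$.

Let $K,x,y$ be as in Definition~\ref{nondeg}, with $\Gamma_x(n)\succeq e^{-\chi n}$. By the uniform upper bound \cite{Fu97}, the positive exponent of $K$ equals $\chi$. It is also the largest exponent, so for each $\beta>0$ there is $T$ with $\|\Der f^T\|<e^{(\chi+\beta)T}$ on $\pi(K)$. While the orbits of $\pi x$ and $\pi y$ are close, their distance grows by at most this factor every $T$ steps. At time $n$ their distance is bounded away from zero. Hence $|\pi x-\pi y|\ge ce^{-(\chi+\beta)n}$.
\end{proof}

\section{Expanding and rational maps: proof of Theorems~\ref{D} and~\ref{E}}\label{s:exp}

Without a stable direction, we can apply Proposition~\ref{polygon} to the Euclidean distance itself, and no nondegeneracy is needed.

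\begin{proof}[\bf Proof of Theorem~\ref{D}]
We are in case (E). As before, let $\psi$ satisfy the conclusions of Proposition~\ref{dichotomy} and Lemma~\ref{ties}, and suppose that $\pi(K)$ supports a maximizing measure for a rigid $K$. By Lemma~\ref{reduction}, it suffices to derive a contradiction.

The pseudometric $\varrho(x,y)\coloneqq|\pi x-\pi y|$ is expanding. Only the lower bound in \eqref{expanding} needs comment. If $x$ and $y$ agree on $[0,t)$, their orbits are close, and so are expanded, at all but a bounded number of these times. Each remaining step multiplies their distance by at least a constant. For if the points are not close, they differ at a bounded positive position, and so their images are not close either.

Apply Proposition~\ref{polygon} to $\varrho$. Put $y^i\coloneqq[x^i,x^{i+1}]$, and define $\cL$ by \eqref{L}. By (ii), (iii) and \eqref{expanding}, the point $\pi\sigma^ty^i$
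\begin{itemize}
\item equals $\pi\sigma^tx^{i+1}$ for $t\ge0$;
\item is within $Ce^{-c_0n}\gamma$ of $\pi\sigma^t\tx^i$ for $-c_0n\le t<0$;
\item is at distance $\preceq e^{-\alpha c_0n}\gamma$ from $\pi\sigma^tx^i$ for $t<-c_0n$.
\end{itemize}
By (i), all the points occurring in $\cL$ are thus within $e^{-c_2n}\gamma$ of $\pi(K)$, for some $c_2\in(0,\alpha c_0)$. The Lipschitz function $\tpsi$ vanishes on $\pi(K)$. The coboundary contributes nothing at time $n+1$, and $\preceq e^{-\alpha n}\gamma$ at time $-n$. Hence
\begin{equation}\label{upperE}
|\cL(\psi\circ\pi)|\preceq e^{-c_2n}\gamma .
\end{equation}

Fix a rational $\beta\in(0,c_0)$ with $a\kappa\beta<c_2$. Put $k\coloneqq\lfloor\beta n\rfloor$ and $Z\coloneqq\{x:x_{[0,k]}=x^1_{[-j,k-j]}\}$. The terms of $\cL(\one_Z\pi)$ with $t\ge0$ vanish. For $t<0$, the term with index $t$ is
\[
\sum_i\one_Z(\sigma^tx^i)\,(\pi\sigma^tx^i-\pi\sigma^ty^i).
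\]
By (iv), it vanishes unless $t=-j$ or $t<-k/(4D)$. For $t=-j$ only $i=1$ contributes, and the term has size $\approx\gamma$. The other terms have total size $\preceq e^{-\alpha k/(4D)}\gamma$. So $|\cL(\one_Z\pi)|\succeq\gamma$. Lemma~\ref{ties}, with $H>\alpha+c_2$, and \eqref{upperE} give $1\preceq e^{a\kappa k-c_2n}$, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{E}]
Over the hyperbolic rational maps of a given degree, the joint locking set for $C^1$ potentials is open by \cite[Theorem~B]{HHJL26}. By Theorem~\ref{D}, its intersection with each fibre $\{f\}\times C^s$ is dense in that fibre. This proves the first case. The second follows, because the hyperbolic parameters are open and dense in $[-2,1/4]$ by \cite{GS97,Ly97}.
\end{proof}

\appendix
\section{Proofs of the auxiliary lemmas}\label{app}

\begin{proof}[\bf Proof of Lemma~\ref{coding}]
(i) There are countably many subshifts of finite type. By expansivity, distinct codings with the same domain are uniformly separated in the separable space $C^0(\Sigma,M)$.

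(ii) By uniform continuity, the orbits of $\pi x$ and $\pi y$ are close at all times $|t|\le k-C$. Hyperbolicity gives the bound.

(iii) Sequences with different zeroth letters have images at distance at least $c$. So $\pi(Z)$ and $\pi(\Sigma\smallsetminus Z)$ are at distance at least $cL^{-k}$, where $L<e^\kappa$ is the Lipschitz bound. For large $k$ this exceeds $e^{-\kappa k}$. Let $\theta_Z$ be the sum of the members of $\cB_{\kappa k}$ whose supports meet $\pi(Z)$.

(iv) Let $\Lambda$ be the minimal set. By zero entropy and hyperbolicity, it is covered by $e^{o(k)}$ sets of diameter $Ce^{-\chi_0k}$. So it has box dimension zero and is totally disconnected. Partition it into clopen pieces of diameter below the expansivity constant. The itineraries of its full orbits form a minimal subshift $K$ of zero entropy, with a natural map onto $\Lambda$. Given $x\in K_n$, choose for each $t$ a point of $K$ that agrees with $\sigma^tx$ on $[-n/2,n/2]$. The images of these points form a pseudo-orbit whose errors tend to zero as $n\to\infty$. For large $n$, let $\pi x$ be the unique point of $\Omega$ that shadows it (in forward time, in case (E)). Then $\pi$ is continuous and $\pi\sigma=f\pi$. The pieces are at positive distances from each other, so $\pi x$ determines $x$ in case (H) and $x_{[0,\infty)}$ in case (E). In case (E), expansivity also shows that $x_{[0,\infty)}$ determines $\pi x$. Take $\Sigma=K_n$.
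\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lock}]
Let $V$ be the closed $e^{-q}$-neighbourhood of $\cO$. Then $\zeta_\cO\ge0$, with $\zeta_\cO=0$ on $\cO$ and $\zeta_\cO=1$ outside $V$. If $q$ is large, a segment of a nonwandering orbit that stays in $V$ follows $\cO$, and the sum of its distances to $\cO$ is bounded. Let $\eta\in C^1(M,\R)$. The Birkhoff sum of $\eta-\int\eta\,\mathrm{d}\mu_\cO$ over such a segment is then $O(\|\eta\|_{C^1})$. Cut an orbit at its visits to the complement of $V$. The ergodic theorem gives
\[
\Bigl|\int\eta\,\mathrm{d}\nu-\int\eta\,\mathrm{d}\mu_\cO\Bigr|\le C\|\eta\|_{C^1}\,\nu(M\smallsetminus V)
\]
for every invariant $\nu$. In particular $\nu(M\smallsetminus V)>0$ if $\nu\ne\mu_\cO$. So $\mu_\cO$ is the only maximizing measure of $\psi-\ve\zeta_\cO+\eta$ whenever $C\|\eta\|_{C^1}<\ve$.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{estimates}]
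(i) By exhaustion we may assume that $I$ is finite. Put $\Delta_t\coloneqq\pi\sigma^tx-\pi\sigma^ty$, $w_t\coloneqq\lambda^{\dist(t,\Z\smallsetminus I)}$, and $U\coloneqq\sup_t|\Delta_t|/w_t<\infty$. Note that $\sum_{t'}\lambda_1^{|t-t'|}w_{t'}\le Cw_t$. Given $\delta>0$, we have $|\Delta_t|\le\delta$ unless $t$ is within a bounded distance of $\Z\smallsetminus I$. So $|\Delta_t|^2\le(\delta U+C_\delta)w_t$. Since $\Delta_{t+1}=A_t\Delta_t+O(|\Delta_t|^2)$, formula \eqref{green} gives $U\le C(\delta U+C_\delta)$. Choose $\delta$ with $C\delta\le1/2$.

(ii) Let $I=[0,m)$. Let $P_1,P_2,P_3,P_4$ be the images under $\pi\sigma^t$ of $x,x',y,y'$, where $x'$ has the past of $x$. By (i),
\begin{align*}
|P_1-P_2|,\ |P_3-P_4|&\le d^u_t\coloneqq C\lambda^{\max\{m-t,0\}},\\
|P_1-P_4|,\ |P_2-P_3|&\le d^s_t\coloneqq C\lambda^{\max\{t,0\}}.
\end{align*}
Put $v_t\coloneqq P_1-P_2+P_3-P_4$. For any function $\zeta$ on $\R^d$ with bounded $C^2$ norm,
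\begin{equation}\label{second}
\zeta(P_1)-\zeta(P_2)+\zeta(P_3)-\zeta(P_4)=\Der\zeta(P_1)v_t+O\bigl(\|\zeta\|_{C^2}\,d^s_td^u_t\bigr).
\end{equation}
Indeed, subtract the linear part at $P_1$. The remainder has derivative $O(\|\zeta\|_{C^2}\max\{d^s_t,d^u_t\})$ on the convex hull of the four points. These can be grouped into two pairs of opposite signs at distance at most $\min\{d^s_t,d^u_t\}$.

Applied to $F$, equation \eqref{second} reads $v_{t+1}=A_tv_t+O(d^s_td^u_t)$. By \eqref{green},
\[
\sum_t|v_t|\le C\sum_td^s_td^u_t\le Cm\lambda^m .
\]
Now apply \eqref{second} to an extension of $\zeta$, and sum over $t$.
\end{proof}

\end{document}
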